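\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathsf{G}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
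\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\DM}{DM}
\newcommand{\Swb}{\overline{\Sw}}

\begin{document}

\title[Integrality of the Swan class]{Asymptotic Tor over logarithmic
products and integrality of the Swan class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be a variety over a complete discretely valued field of mixed
characteristic with perfect residue field. Kato and Saito attached to an
$\ell$-adic sheaf on $U$ its Swan class, a system of zero-cycle classes
with cyclotomic coefficients on the closed fibers of the compactifications
of $U$. Generalizing the Hasse--Arf theorem, they conjectured that this
class is integral, and they proved it for curves. We prove it in every
dimension. The main tool is an asymptotic Euler characteristic $\eta$ of
$\Tor$ sheaves, modelled on Hochster's function and similar to Dao's. A change of
rings formula shows that $\eta$ is a trace on relative Chow motives. As an
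application we obtain a divisibility theorem for Swan conductors.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns an integrality property of a ramification invariant
that is defined by the high $\Tor$ modules over a hypersurface. We begin
with the notions involved. For modules $M,N$ over a local hypersurface $R$
whose high $\Tor$ modules have finite length, Hochster \cite{Ho} introduced
$$\theta^R(M,N)=\ell(\Tor^R_{2m}(M,N))-\ell(\Tor^R_{2m-1}(M,N)),
\qquad m\gg0.$$
Dao \cite{Da} interpreted $\theta^R/2$ as the growth rate of the
alternating sums of these lengths, and so extended it to a function
$\eta^R$ over complete intersections. His method is to control the growth
by Eisenbud operators. This makes $\eta^R$ additive and gives a change of
rings formula, which in good cases turns it into a finite Euler
characteristic.

Now let $K$ be a complete discretely valued field of characteristic $0$ with
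perfect residue field $F$ of characteristic $p>0$, and let $\ell\neq p$ be a
prime. The Swan conductor of a Galois representation of $K$ is defined as an
average over a finite group, and by the Hasse--Arf theorem it is an integer.
Kato and Saito \cite{KS3} extended the conductor to constructible sheaves
$\FF$ on any separated $K$-scheme $U$ of finite type, using a sheaf version
of $\theta$. For a ring $E$ put
$$F_0\GG(\partial_FU)_E=\varprojlim_X\,\bigl(F_0\GG(X_F)\otimes E\bigr).$$
Here $X$ runs over the compactifications of $U$ over $\OO_K$, and $F_0\GG$
is the subgroup generated by closed points in the Grothendieck group of
coherent sheaves. The Swan class $\Sw_U\FF$ and the total Swan class
$\Swb_U\FF$ lie in $F_0\GG(\partial_FU)_{\QQ(\zeta_{p^\infty})}$. Their
definition involves character values, division by the order of a Galois
group, and division by the degree of an alteration.

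Kato and Saito conjectured that the Swan class nevertheless has no
denominators (\cite{KS3}, 0.7 and Conjecture 7.2.8). They proved that it
comes from $F_0\GG(\partial_FU)_\ZZ$ when $\dim U\leq1$ (\cite{KS3},
Theorem 3). Our purpose is to remove the restriction on the dimension. A
valuation $v$ at a point of $U$ which dominates $\OO_K$ and has residue
field finite over $F$ will be called a \emph{place} of $U$. Its centers
define an element $[v]$ of $F_0\GG(\partial_FU)_\ZZ$.

\begin{thm}\label{main}
Let $U$ be a separated scheme of finite type over $K$, and let $\FF$ be a
constructible $\Fl$-sheaf or $\Qb_\ell$-sheaf on $U$. Then each of
$\Sw_U\FF$ and $\Swb_U\FF$ is a finite sum $\sum n_i[v_i]$, where the $n_i$
are integers and the $v_i$ are places of $U$. In particular, both classes
lie in the image of
$$F_0\GG(\partial_FU)_\ZZ\longrightarrow
F_0\GG(\partial_FU)_{\QQ(\zeta_{p^\infty})}.$$
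\end{thm}

The field $F$ is an arbitrary perfect field, and no resolution of
singularities is assumed. Kato and Saito also define finer classes,
supported on the wild ramification locus, and expect these to be integral
too. We do not prove that refinement; see Question \ref{support}.

Section \ref{prelim} collects what we need about alterations, logarithmic
products and motives. In Section \ref{eta} we use Eisenbud operators, as in \cite{Da}, on the
logarithmic self-product of a semistable scheme. This product is locally a
hypersurface whose equation comes from the base. Its Eisenbud operators
therefore glue, and a change of rings expresses $\eta$ as a classical
ramification number times an ordinary intersection product. In Section
\ref{trace} we deduce that $\eta$ is a trace on Chow motives over $U$. This
lets us compute the Swan class on Galois alterations, although the group
does not act freely on them. Section \ref{residue} proves an integrality
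theorem for Lefschetz classes over $F$, by fibering over a curve and
applying the Hasse--Arf theorem once for each dimension. In Section
\ref{integral} we lift the resulting closed points to places and prove
Theorem \ref{main}. The last section contains applications and questions.

Several ingredients have precedents. Logarithmic products and the passage
to the closed fiber of a semistable alteration are central in \cite{KS1}.
Theorem \ref{change}, Lemma \ref{boundary} and Proposition
\ref{projection} are versions of computations in \cite{KS1,KS2,KS3}, which
we prove in the form we need. Extending an invariant from smooth to
arbitrary varieties by weights is an idea of Gillet--Soul\'e \cite{GS} and
Bondarko \cite{Bo}. Motivic Lefschetz classes over a field were studied by
Olsson \cite{Ol}. In equal characteristic, Theorem \ref{charp} is related
to the integrality of characteristic cycles \cite{Sa} and to Abe's work
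\cite{Ab1,Ab2}; we do not use those results. The proof for curves in
\cite{KS3} is different from ours: it rests on an explicit formula for
sheaves of rank one.

\section{Notation and preliminary results}\label{prelim}

Put $S=\Spec\OO_K$. Let $\pi_K$ be a uniformizer, and let $\ord$ be the
valuation of $\overline K$ with $\ord\pi_K=1$. We use the intersection theory
of \cite{Fu}, including its Chapter 20 for schemes over $S$. For $X$ proper
over $S$, and $U$ separated of finite type over $K$, put
$$A(X)=\CH_0(X_F)\otimes\Qb,\qquad A(\partial U)=\varprojlim_XA(X).$$
By Riemann--Roch (\cite{Fu}, 18.3), Chow groups over a field agree rationally
with the graded Grothendieck groups, compatibly with proper direct images
and local complete intersection pullbacks. In particular
$F_0\GG(\partial_FU)_{\QQ(\zeta_{p^\infty})}\subseteq A(\partial U)$.

\begin{dfn}
A \emph{place} $v$ of $U$ is a point $x\in U$ together with a valuation ring
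of $\kappa(x)$ that dominates $\OO_K$ and has residue field $k(v)$ finite
over $F$. A map from $U$ to a proper $S$-scheme $X$ induces
$\Spec k(v)\to X_F$, and $[v]_X$ denotes the direct image of the fundamental
cycle. These cycles define $[v]\in F_0\GG(\partial_FU)_\ZZ$. We write
$\Lambda(U)\subseteq A(\partial U)$ for the subgroup generated by the images
of all the $[v]$.
\end{dfn}

\subsection*{Alterations}
Let a finite group $G$ act on a regular scheme. A stable divisor
$D=\sum D_i$ with simple normal crossings is \emph{$G$-strict} if for all $g$
and $i$ either $gD_i=D_i$ or $gD_i\cap D_i=\emptyset$. A \emph{Galois
alteration} of an integral $G$-scheme $Y$ consists of a surjection
$G'\to G$ of finite groups, with kernel $H$, and a projective equivariant
alteration $Y'\to Y$ such that $\kappa(Y')^H$ is purely inseparable over
$\kappa(Y)$.

Let $\OO$ be a discrete valuation ring with uniformizer $\pi$ and perfect
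residue field. A pair $(Z,D)$ is \emph{semistable} over $\OO$ if $Z$ is
regular, flat and projective over $\OO$, its closed fiber $Z_s$ is reduced,
and $D\supseteq Z_s$ is a divisor with simple normal crossings. Then $Z$ is
locally \'etale over
\begin{equation}\label{chart}
\Spec\OO[t_0,\dots,t_d]/(t_0\cdots t_r-\pi),\qquad D=V(t_0\cdots t_m),\quad
r\leq m\leq d.
\end{equation}
We write $Z_s^\circ$ for the set of points of $Z_s$ lying on only one
component of $D$.

We use de Jong's theorem, as refined by Gabber and Vidal.

\begin{thm}\label{alter}
\textup{(\cite{dJ}, \S5; \cite{Vi}, 4.4; \cite{Zh}, 3.8)}
Let $C_0$ be $S$ or $\mathbb P^1_F$. Let $G$ act over $C_0$ on an integral
scheme $Y$ that is projective and surjective over $C_0$. There is a Galois
alteration $(Y',G')$ with $Y'$ regular, whose Stein factorization
$Y'\to C\to C_0$ has the following property.
\begin{enumerate}
\item If $C_0=S$, the preimage of a prescribed stable proper closed subset
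of $Y$ lies in a $G'$-strict divisor $D$ such that $(Y',D)$ is semistable
over $C$.
\item If $C_0=\mathbb P^1_F$, the closed fibers of $Y'\to C$ are reduced, and
every finite stable union of them is a $G'$-strict divisor.
\end{enumerate}
\end{thm}

To apply the references, first normalize $Y$ and take the Stein
factorization, which makes the generic fiber geometrically irreducible. If
the action is not faithful, treat the image of $G$ and then form a fiber
product of groups.

\subsection*{Logarithmic products}
Let $(D_i)$ be a finite family of effective Cartier divisors on $Z$. Let
$Z\to X$ be a morphism, and suppose $X$ carries a Cartier divisor with
pullback $\sum m_iD_i$. The \emph{log product of $Z$ over $X$} classifies
pairs of points $z_1,z_2$ of $Z$ with the same image in $X$, together with
isomorphisms
$$u_i\colon z_1^*\OO(D_i)\xrightarrow{\ \sim\ }z_2^*\OO(D_i)$$
that respect the canonical sections and satisfy $\bigotimes u_i^{m_i}=1$
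(\cite{KS3}, 1.3). On $S$ we always use the closed point as divisor, and on
$\Spec F$ the empty divisor. The diagonal lifts to the \emph{log diagonal}
$\Delta$, on which all $u_i$ are $1$.

Suppose that $(Z,D)$ is semistable of relative dimension $d$ over $C$. Here
$C$ is either the spectrum of a discrete valuation ring finite over $\OO_K$,
or a smooth curve over $F$; in the second case $D$ is a finite union of
fibers that includes the singular ones. Let $P$ and $P_C$ be the log products
of $Z$ and $C$ over $S$, respectively over $F$. For either projection,
\begin{equation}\label{smooth}
P\longrightarrow Z\times_CP_C\quad\text{is smooth of relative dimension }d.
\end{equation}
Indeed, in a chart \eqref{chart} the other point is specified by
$u_0,\dots,u_m,t_{m+1},\dots,t_d$, with $u_0\cdots u_r$ prescribed. Let
$P_1\subseteq P$ be the preimage of the log diagonal of $P_C$, and let $P_s$
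be the fiber of $P_1$ over a closed point $s\in C$. Then $P_1\to Z$ and
$P_s\to Z_s$ are smooth, and $\Delta$ induces sections $\Delta_1$ and
$\Delta_s$ of these maps.

\subsection*{Ramification numbers}
Let $L/K$ be finite. For distinct $K$-embeddings $a,b\colon L\to\overline K$
put
$$\nu_L(a,b)=\min_{x\in L^\times}\ord\bigl(b(x)/a(x)-1\bigr),\qquad
\nu_L(b,b)=-\sum_{a\neq b}\nu_L(a,b).$$
This symmetric function is Galois invariant, so it is also a function on
$\Spec(L\otimes_KL)$. For $a\neq b$ it vanishes if $a$ and $b$ differ on the
residue field, and otherwise the minimum is attained at a uniformizer. If
$L'/L$ is finite and $b'$ extends $b$, then
\begin{equation}\label{herbrand}
\nu_L(a,b)=\sum_{a'|_L=a}\nu_{L'}(a',b').
\end{equation}
For $a\neq b$ this is the logarithmic form of \cite{Se1}, IV, Proposition 3,
whose proof does not use normality. The case $a=b$ follows by summation.

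For a nontrivial automorphism $g$ of a discretely valued field $L$, put
$j(g)=\min_x\ord_L(gx/x-1)$, where $\ord_L$ is the normalized valuation. The
logarithmic different $\delta_{L/K}$ is the exponent of the different minus
$e_{L/K}-1$. In a tower,
$\delta_{L/K}=\delta_{L/L_1}+e_{L/L_1}\delta_{L_1/K}$. We use the Hasse--Arf
theorem in the following form.

\begin{thm}\label{artin}\textup{(\cite{Se2}, 19.1)}
Let $I$ be the group of a totally ramified Galois extension $L/L_1$ of
complete discretely valued fields with perfect residue field. The function
$\sw_I$ with $\sw_I(g)=-j(g)$ for $g\neq1$ and $\sw_I(1)=\delta_{L/L_1}$ is a
character of $I$.
\end{thm}

\subsection*{The Swan class}
We recall the definitions of \cite{KS3}, 0.4 and 0.5. Let $f\colon V\to U$ be
a finite \'etale Galois cover of smooth connected $K$-varieties, with group
$G$. Let $X$ be a compactification of $U$ whose boundary is a Cartier
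divisor. Choose $Z$ regular, integral and proper over $X$ such that
$T=Z\times_XU$ is the complement of a divisor with simple normal crossings
and admits an alteration $\epsilon\colon T\to V$ over $U$. Let $P$ be the log
product of $Z$ over $S$. For a subvariety $\Gamma\subseteq T\times_UT$ of
dimension $\dim T$, with closure $\overline\Gamma\subseteq P$, put
\begin{equation}\label{defeta}
\eta(\Gamma)=[\Tor^P_{2m}(\OO_{\overline\Gamma},\OO_\Delta)]-
[\Tor^P_{2m-1}(\OO_{\overline\Gamma},\OO_\Delta)]\in F_0\GG(Z_F),
\qquad m\gg0,
\end{equation}
and extend linearly. Let $\Gamma_\sigma$ be the graph of $\sigma\in G$. The
direct images on $X$ of
\begin{equation}\label{defJ}
\frac1{\deg\epsilon}\,
\eta\bigl((\epsilon\times\epsilon)^![\Gamma_\sigma]\bigr)
\end{equation}
do not depend on $Z$ and define $J(\sigma)\in F_0\GG(\partial_FU)_\QQ$,
written $f_*j(\sigma)$ in \cite{KS3}. It vanishes unless the order of
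$\sigma$ is a power of $p$. If $\FF$ corresponds to an $\Fl$-representation
of $G$ with Brauer character $\chi$, then
\begin{equation}\label{defsw}
\Swb_U\FF=-\frac1{|G|}\sum_{\sigma\in G}\chi(\sigma)J(\sigma),\qquad
\Sw_U\FF=\Swb_U\FF-\chi(1)\,\Swb_U\Fl.
\end{equation}
For general $U$ and $\FF$, choose a stratification by smooth connected
subschemes on which $\FF$ is locally constant. Each class is then the sum of
the direct images of the classes on the strata (\cite{KS3}, Proposition 1).
A $\Qb_\ell$-sheaf is treated by reduction modulo $\ell$.

\subsection*{Traces on motives}
Let $B$ be quasi-projective over a perfect field. Let $\Chow(B)$ be the
category of Chow motives over $B$ with coefficients in $\Qb$ (\cite{CH}). Its
objects are summands of sums of twists of motives of smooth varieties $T$
projective over $B$. Its morphisms are given by the groups
$\CH_*(T\times_BT')\otimes\Qb$. A \emph{trace} on $\Chow(B)$ is a linear
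function $t$ on endomorphisms, with values in a $\Qb$-vector space, such that
$t(\alpha\beta)=t(\beta\alpha)$ whenever both composites are defined.

\begin{lem}\label{extend}
A trace $t$ determines elements $t(g,Y)$, for $Y$ quasi-projective over $B$
and $g$ a $B$-automorphism of finite order. They depend only on the
isomorphism class of $(Y_{\rm red},g)$ and satisfy:
\begin{enumerate}
\item $t(g,Y)=t(\Gamma_g)$ if $Y$ is a smooth variety projective over $B$.
\item $t(g,Y)=t(g,Y_1)+t(g,Y\setminus Y_1)$ for $Y_1$ closed and stable.
\item $t(g,Y)=0$ if $g$ preserves no connected component of $Y$.
\item If $(Y',G')$ is a Galois alteration of $(Y,G)$ with kernel $H$, then
after restriction to a suitable dense stable open subset of $Y$,
$$t(g,Y)=\frac1{|H|}\sum_{g'\mapsto g}t(g',Y').$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\DM(B)$ be the category of constructible Beilinson motives \cite{CD},
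with scalars extended to $\Qb$ and idempotents split. It has a bounded weight
structure \cite{Bo,He}, whose heart is $\Chow(B)$ by \cite{Ji}. Hence
$K_0(\Chow(B))=K_0(\DM(B))$ (\cite{Bo}), and $M\mapsto t(\mathrm{id}_M)$
extends to a homomorphism $t$ on $K_0(\DM(B))$. For $a\colon Y\to B$ put
$M(Y)=a_!\Qb$. Decompose it into eigensummands $M(Y)_\zeta$ under $g$, and set
$$t(g,Y)=\sum_\zeta\zeta\cdot t([M(Y)_\zeta]).$$
Then (1) is clear. The localization triangle is equivariant, so it splits
into triangles of eigensummands, which gives (2). If $g$ permutes $m>1$
components cyclically, then $M(Y)_\zeta\cong M(Y)_{\zeta\xi}$ whenever
$\xi^m=1$, which gives (3). For (4), shrink $Y$ until $Y'\to Y'/H$ is finite
\'etale and $Y'/H\to Y$ is finite and radicial. Then $M(Y)=M(Y')^H$, by
\'etale descent and invariance under finite radicial surjections
(\cite{CD}, 14.3). Decomposing $M(Y')$ under $G'$ reduces (4) to the formula
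for the character of the $H$-invariants of a representation.
\end{proof}

If $G$ acts on $Y$ over $B$ and $\chi$ is a class function on $G$, put
$$t_G(\chi,Y)=\frac1{|G|}\sum_{g\in G}\chi(g)\,t(g,Y).$$
We keep the letter $\chi$ for its restrictions and inflations.

\begin{cor}\label{reduce}
The following hold modulo integer combinations of the same expressions for
stable, nowhere dense, closed subschemes of the schemes involved.
\begin{enumerate}
\item $t_G(\chi,Y)\equiv\sum_it_{G_i}(\chi,Y_i)$, where the $Y_i$ represent
the orbits of irreducible components of $Y$ and the $G_i$ are their
stabilizers.
\item $t_G(\chi,Y)\equiv t_{G'}(\chi,Y')$ for a Galois alteration $(Y',G')$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), remove the pairwise intersections of the components and use
\ref{extend}(2),(3). For (2), use \ref{extend}(2),(4).
\end{proof}

\section{Asymptotic behavior of $\Tor$ over a log product and the function
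$\eta$}\label{eta}

In this section and the next, $U$ is a smooth connected quasi-projective
$K$-variety. Fix an integral projective compactification $X$ over $S$ such
that $X\setminus U$ is the support of an effective Cartier divisor
$X_\infty$.

\begin{dfn}
A \emph{model} is an integral projective $X$-scheme $Z$, flat over $S$, such
that $Z$ and the reduced preimage $D$ of $X_\infty$ form a semistable pair
over $\Gamma(Z,\OO_Z)$. This ring is $\OO_L$ for a finite extension $L/K$. We
call $T=Z\setminus D$ the \emph{interior} of $Z$ and put $d=\dim T$.
\end{dfn}

The interior is smooth over $K$ and projective over $U$, and it need not
dominate $U$. By Theorem \ref{alter}, every integral $G$-scheme $Y$ projective
over $U$, with $G$ acting over $U$, has a Galois alteration that is the
interior of an equivariant model with strict $D$. To see this, compactify $Y$
over $X$, and make the compactification equivariant by taking the closure of
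$Y$ in the product of its $G$-translates. After alteration, the preimage of
$X_\infty$ is a divisor, hence a union of components of the divisor given by
the theorem.

Fix a model $Z$, and let $P$ be its log product over $S$. Let
$P_X\subseteq P$ be the closed subscheme cut out by the conditions that
define the log product over $(X,X_\infty)$. The part of $P_X$ over $T$ is
$T\times_UT$.

Let $\pi$ be a uniformizer of $L$. Let $\Phi$ be its Eisenstein polynomial
over the maximal unramified subextension of $L/K$, of degree $e$. Put
$$h(u)=\pi^{-e}\Phi(\pi u)=(u-1)h_1(u),\qquad R=\OO_L[u]/(h).$$
Then $\Spec R$ is an open and closed part of the log product of
$\Spec\OO_L$, and it contains the log diagonal $u=1$. The roots of $h$ are
the ratios $\pi'/\pi$ with $\Phi(\pi')=0$. So the function $\nu=\nu_L$ on
$\Spec(L\otimes_KL)$ vanishes outside $\Spec R$, and on $\Spec R[1/p]$ it is
given by
\begin{equation}\label{nu}
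\nu=\ord(u-1)\ \text{ where }h_1=0,\qquad
\nu=-\ord h_1(1)\ \text{ where }u=1.
\end{equation}
We regard $\nu$ as a locally constant function on $P_K$.

\begin{prop}\label{operators}
Let $\MM,\mathcal N$ be coherent sheaves on the part of $P$ over $\Spec R$.
On small affine open subsets there are canonical morphisms $\MM\to\MM[2]$ in
the derived category, compatible with restriction. The resulting maps of
sheaves $\Tor^P_{i+2}(\MM,\mathcal N)\to\Tor^P_i(\MM,\mathcal N)$ are
isomorphisms for $i\gg0$.
\end{prop}

\begin{proof}
By \eqref{smooth}, this part of $P$ is smooth over the hypersurface $h=0$ in
$Z\times\mathbb A^1$. So it is locally the hypersurface $h=0$ in a scheme
$\widetilde P$ smooth over $Z\times\mathbb A^1$. We take the Eisenbud
operator \cite{Ei} of this presentation. It is obtained by lifting the
differential of a free resolution of $\MM$ and dividing its square by $h$, so
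it depends only on $\widetilde P$ modulo $h^2$. A smooth affine scheme has a
unique smooth lifting over a square zero thickening of the base, up to
isomorphism. Hence the operator does not depend on $\widetilde P$. Finally,
$\widetilde P$ is regular, so its high $\Tor$ sheaves vanish. The last
assertion follows from the change of rings sequence (\cite{Da}, 2.2 and 3.1).
\end{proof}

Thus \eqref{defeta} is twice the average growth of the alternating sums of
the classes $[\Tor_i^P(\OO_{\overline\Gamma},\OO_\Delta)]$. It is Dao's
$2\eta_1$, with classes of sheaves in place of lengths.

The scheme $P_s$ is open and closed in $(P_F)_{\rm red}$. For a cycle
$\alpha$ on $P_K$, let $\spe\alpha$ be the part on $P_s$ of its
specialization over $S$. That is, we intersect the closure of $\alpha$ with
the divisor of $\pi_K$ and restrict to $P_s$.

\begin{thm}[Change of rings]\label{change}
For every $d$-cycle $\alpha$ on $T\times_UT$,
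\begin{equation}\label{formula}
\eta(\alpha)=\Delta_s^!\,\spe(\nu\cdot\alpha)\quad\text{in }A(Z).
\end{equation}
\end{thm}

\begin{proof}
We may assume $\alpha=[\Gamma]$ with $\Gamma$ integral. Both sides vanish
unless $\Gamma$ lies over $\Spec R$, so we work over $\Spec R$. Put
$\MM=\OO_{\overline\Gamma}$ and consider the spectral sequence
$$E^2_{i,n}=\Tor_i^{P_1}\bigl(\Tor_n^P(\MM,\OO_{P_1}),\OO_\Delta\bigr)
\Longrightarrow\Tor_{i+n}^P(\MM,\OO_\Delta).$$
It is confined to $0\leq i\leq d$, since $\Delta_1$ is a section of a smooth
map.

As $P$ is flat over $R$, the inner $\Tor$ sheaves are the homology of
$$\cdots\xrightarrow{\ u-1\ }\MM\xrightarrow{\ h_1\ }\MM
\xrightarrow{\ u-1\ }\MM.$$
Exactly one of $h_1$ and $u-1$ is zero on the integral scheme
$\overline\Gamma$. In the first case the homology in positive degrees is
$\MM/(u-1)\MM$ in each even degree and zero in odd degrees. In the second it
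is $\MM/h_1(1)\MM$ in each odd degree and zero in even degrees. Let
$x\in\GG(P_s)$ be the class of the even homology minus that of the odd
homology. It is supported in dimension at most $d$.

The functions $u-1$ and $h_1(1)$ are algebraic over $K$. If such a function
$c$ is nonzero, then a power of $c$ differs from a power of $\pi_K$ by a unit
on the normalization of $\overline\Gamma$. So
$\operatorname{div}c=\ord(c)\operatorname{div}\pi_K$ as cycles. By
\eqref{nu}, the $d$-dimensional cycle of $x$ is $\spe(\nu\cdot\alpha)$.

The operators of Proposition \ref{operators} act on the spectral sequence,
lowering $n$ by $2$. They are isomorphisms for $n\gg0$ on $E^2$, and hence on
each of the finitely many later pages. So the images of the differentials are
eventually periodic too. It follows that the difference between the classes
in a large even and a large odd total degree is the same on every page.
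Therefore $\eta(\Gamma)=\Delta_s^*x$ in $\GG(Z_s)$. By Riemann--Roch for the
regular embedding $\Delta_s$ of codimension $d$, this is the right side of
\eqref{formula}.
\end{proof}

The right side of \eqref{formula} makes sense on $\CH_d((P_X)_K)$, and we use
it to define $\eta$ there.

\begin{lem}\label{boundary}
The function $\eta$ vanishes on $d$-cycles of $(P_X)_K$ that lie over $D$.
Hence it factors through $\CH_d(T\times_UT)$.
\end{lem}

\begin{proof}
Let $\alpha$ lie over a component $D_i$ of $D$ that is flat over $S$. Put
$W=D_i\cap Z_s$. Then $\xi=\spe(\nu\cdot\alpha)$ is supported on
$P_X\cap(P_s\times_ZW)$. Over $D_i$ both canonical sections of $\OO(D_i)$
vanish, so $u_i$ can be scaled freely. Scaling it on the log diagonal gives a
closed immersion of smooth $W$-schemes
$$\iota\colon\Gm\times W\longrightarrow P_s\times_ZW.$$
Let $m_i>0$ be the multiplicity of $D_i$ in the pullback of $X_\infty$. Then
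$\iota^{-1}(P_X)=\mu_{m_i}\times W$, so $\iota^!\xi$ is represented by a
$1$-cycle on $\mu_{m_i}\times W$. The class $\Delta_s^!\xi$ is its
intersection with the divisor $\{1\}\times W$. Every component of the cycle
either misses this divisor or lies in it, and the normal bundle of the
divisor is trivial. So the intersection is zero. The second assertion follows
from the excision sequence for Chow groups.
\end{proof}

\section{The function $\eta$ as a trace}\label{trace}

We first show that zero-cycles on a model define classes on all
compactifications of $U$ at once.

\begin{lem}\label{rho}
For each model $Z$ there is a unique linear map
$\rho_Z\colon A(Z)\to A(\partial U)$ such that
$$\rho_Z([w]_Z)=[k(w):k(v)]\,[v]$$
whenever $w$ is a place of $T$ and $v$ is the induced place of $U$. For an
$X$-morphism $f\colon Z'\to Z$ of models, $\rho_Zf_*=\rho_{Z'}$.
\end{lem}

\begin{proof}
Let $X'$ be a compactification of $U$, and let $W\subseteq Z\times_SX'$ be the
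closure of the graph of $T\to X'$. We claim that $A(W)\to A(Z)$ is bijective.

Let $y'\in W$ be a closed point, with image $y\in Z$. The punctured spectrum
of $\OO_{W,y'}$ is Jacobson, so some closed point of $T$ specializes to $y'$.
Let $C$ be the normalization of its closure, and let $k$ be the residue field
of $C$ at its closed point. Since $C$ and $Z$ are regular, $c\colon C\to Z$ is
a local complete intersection morphism. On $C\times_ZW$, the class $c^![W]$
is the class of the section $C$ plus a cycle in the closed fiber. Now pull
back to the closed point of $C$, which kills the second term, and push
forward to the fiber $W_y$. Writing $i_y$ for the regular embedding of $y$ in
$Z$, we get
$$[k:k(y)]\,i_y^![W]=[k:k(y')]\,[y'].$$
So the class $[y']/[k(y'):k(y)]$ depends only on $y$. Hence a zero-cycle on
$W_F$ whose direct image is the zero cycle vanishes in $A(W)$. Every closed
point and every curve in $Z_F$ is the image of one in $W_F$, so cycles and
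rational equivalences lift up to a multiple. This proves the claim.

Define the $X'$-component of $\rho_Z$ as $A(Z)\cong A(W)\to A(X')$. It has the
required value on $[w]_Z$, as one sees from $[w]_W$. The curves $C$ above
show that the classes $[w]_Z$ span $A(Z)$. Uniqueness follows, and so does
compatibility with change of $X'$ and with $f$.
\end{proof}

\begin{prop}\label{projection}
Let $f\colon Z'\to Z$ be an $X$-morphism of models with interiors $T'$ and
$T$, and let $\beta\in\CH_d(T\times_UT')$, where $d=\dim T$. Then
$$f_*\,\eta\bigl((f\times1)^!\beta\bigr)=\eta\bigl((1\times f)_*\beta\bigr)
\quad\text{in }A(Z).$$
\end{prop}

\begin{proof}
Objects attached to $Z'$ carry a prime; note that $L\subseteq L'$. Put
$P''=P\times_ZZ'$, using the second projection of $P$. Each $f^*D_i$ is a
combination of components of $D'$, so there are maps
$$P'\xrightarrow{\ \phi\ }P''\xrightarrow{\ \psi\ }P$$
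extending $f\times1$ and $1\times f$. The map $\psi$ is proper, and
$P'_X=\phi^{-1}\psi^{-1}(P_X)$. Extend $\beta$ to a cycle on the generic fiber
of $\psi^{-1}(P_X)$. By Lemma \ref{boundary} we have to show that
$f_*\eta(\phi^!\beta)=\eta(\psi_*\beta)$.

Extend scalars to a finite Galois extension $N/K$ containing the conjugates
of $L'$. The residue field extension is injective on rational Chow groups,
and extension of scalars commutes with specialization, Gysin maps and direct
images. A pair of embeddings $a,b\colon L\to N$ is an $\OO_N$-point of the
log product of $\Spec\OO_L$. Let $P_{a,b}$ be the pullback of $P$ to this
point. The generic fibers of the $P_{a,b}$ partition $P\otimes N$. Define
$P''_{a,b'}$ and $P'_{a',b'}$ in the same way. Throughout, $a'$ and $b'$ are
embeddings of $L'$ with restrictions $a$ and $b$.

Call $(a,b)$ \emph{close} if $a=b$ or $\nu_L(a,b)>0$. This means that $(a,b)$
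and $(b,b)$ have the same reduction. In that case the closed fiber of
$P_{a,b}$ is a base change of $P_s$, and $\Delta_s$ induces a section
$\Delta''$ of the closed fiber of $P''_{a,b'}$. Put
$$c(a,b')=\Delta''^{\,!}\,\spe(\beta_{a,b'}),$$
where $\beta_{a,b'}$ is the part of $\beta$ on $P''_{a,b'}$ and the
specialization is over $\OO_N$. Put $c(a,b')=0$ if $(a,b)$ is not close.
Proper direct images commute with specialization and with Gysin maps, so
$$\eta(\psi_*\beta)=\sum_{a,b'}\nu_L(a,b)\,f_*c(a,b').$$

By \eqref{smooth}, $\phi\colon P'_{a',b'}\to P''_{a,b'}$ is a morphism between
schemes smooth over $Z'\otimes_{\OO_{L'},b'}\OO_N$. So it is a local complete
intersection morphism, and $\phi^!$ commutes with specialization. If
$(a',b')$ is close, then so is $(a,b)$, and $\phi\circ\Delta'_s=\Delta''$.
Hence
$$\eta(\phi^!\beta)=\sum_{a',b'}\nu_{L'}(a',b')\,c(a,b').$$
The proposition now follows from \eqref{herbrand}.
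\end{proof}

\begin{thm}\label{istrace}
There is a trace $t$ on $\Chow(U)$, with values in $A(\partial U)$, such that
$t(\alpha)=\rho_Z\eta(\alpha)$ for every model $Z$ and every
$\alpha\in\CH_d(T\times_UT)$. For a connected finite \'etale Galois cover
$V\to U$ and an element $\sigma$ of its group, $t(\sigma,V)=J(\sigma)$.
\end{thm}

\begin{proof}
Define $t$ by the stated formula on twists of motives of interiors. On direct
sums of these, add the values on the diagonal entries. We must show
$t(\alpha\beta)=t(\beta\alpha)$.

When $\alpha=f_*$ for a morphism $f$ of models, this is Proposition
\ref{projection} together with Lemma \ref{rho}. Exchanging the two factors
preserves $P_X$, $\Delta_s$ and $\nu$, so $\eta$ is invariant under
transposition. This gives the case $\alpha=f^*$. Now let $\alpha$ be the
class of a subvariety of $T\times_UT'$. Alter its closure in $Z\times_XZ'$ to
a model, with maps $f$ to $Z$ and $f'$ to $Z'$. Then $\alpha$ is a rational
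multiple of $f'_*f^*$, and
$$t(f'_*f^*\beta)=t(f^*\beta f'_*)=t(\beta f'_*f^*).$$

A trace extends uniquely to direct summands. Every smooth connected $V$
projective over $U$ has an alteration $\epsilon\colon T\to V$ by an interior,
and $\epsilon_*\epsilon^*=\deg\epsilon$. So $t$ extends to all of $\Chow(U)$,
and
$$t(\Gamma_\sigma)=\frac1{\deg\epsilon}\,t(\epsilon^*\Gamma_\sigma\epsilon_*)
=\frac1{\deg\epsilon}\,\rho_Z\,
\eta\bigl((\epsilon\times\epsilon)^![\Gamma_\sigma]\bigr).$$
Given a compactification $X'$ with Cartier boundary, we may choose $Z$ mapping
to $X'$. The $X'$-component of $\rho_Z$ is then the direct image, and we
recover \eqref{defJ}. Such $X'$ are cofinal, so $t(\sigma,V)=J(\sigma)$.
\end{proof}

\section{Lefschetz classes over the residue field}\label{residue}

Let $B$ be a projective $F$-scheme. For a smooth projective $F$-variety $Y$
over $B$ and $\alpha\in\CH_{\dim Y}(Y\times_BY)$, let
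$\lambda(\alpha)\in A(B)$ be the direct image of the intersection of $\alpha$
with the diagonal in $Y\times_FY$. This defines a trace on $\Chow(B)$. Indeed,
$\lambda(\alpha\beta)$ and $\lambda(\beta\alpha)$ are both the direct image of
the intersection of $\alpha$ with the transpose of $\beta$. So Lemma
\ref{extend} gives classes $\lambda(g,Y)$.

Suppose $g$ is an automorphism of a regular scheme $Y$ and $D=\sum D_i$ is a
$\langle g\rangle$-strict divisor. Let $Y^{(g)}$ be the complement of those
$D_i$ that $g$ does not preserve. By strictness it contains the fixed locus
$Y^g$. The graph of $g$ lifts to a section $\gamma$ of the log product over
$Y^{(g)}$. All intersections of $\gamma$ with the log diagonal below are
supported on the projective scheme $Y^g$, and we push them forward to $B$. In
the next lemma the $D_i$ are smooth but need not be connected.

\begin{lem}\label{loglef}
Let $Y$ be a smooth projective $F$-variety over $B$, let $g$ be a
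$B$-automorphism of finite order, and let $D$ be $\langle g\rangle$-strict.
Then $\Delta^![\gamma(Y^{(g)})]=\lambda(g,Y\setminus D)$.
\end{lem}

\begin{proof}
For a set $I$ of indices put $D_I=\bigcap_{i\in I}D_i$. If $I$ is stable and
$D_I\neq\emptyset$, then $g$ preserves each $D_i$ with $i\in I$. So
\ref{extend}(2),(3) and inclusion--exclusion give
$$\lambda(g,Y\setminus D)=\sum_I(-1)^{|I|}\lambda(g,D_I),$$
where $I$ runs over the sets of indices of preserved divisors. We prove that
$\Delta^![\gamma(Y^{(g)})]=\gamma^![\Delta]$ equals the same sum, by induction
on the number of preserved divisors. We may work over $Y^{(g)}$. If no
divisor is preserved, this is the definition of $\lambda$.

Otherwise let $D_1$ be preserved. Let $r\colon P\to P^-$ be the map to the log
product formed without $D_1$, and let $\Delta^-$ be the log diagonal of
$P^-$. If $t_1$ is a local equation of $D_1$, then $r^{-1}(\Delta^-)$ is the
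divisor $t_1(u_1-1)=0$ in $Y\times\Gm$. It is Cohen--Macaulay of the expected
dimension, so $r^![\Delta^-]=[\Delta]+[D_1\times\Gm]$. Hence
$$\gamma^![\Delta]=(r\gamma)^![\Delta^-]-\gamma^![D_1\times\Gm].$$
The part of $P$ over $D_1$ is a $\Gm$-torsor over the log product of $D_1$
with respect to the other divisors, and $D_1\times\Gm$ is the preimage of the
log diagonal. So the last term is the class $\gamma^![\Delta]$ formed on
$D_1$. The induction hypothesis applies to both terms on the right.
\end{proof}

\begin{lem}\label{fiber}
Let $(Z,D)$ be semistable over $C$ as in \eqref{smooth}, with
$Z_s\subseteq D$. Let $g$ be an automorphism of finite order of $Z\to C$ that
preserves $s$, such that $D$ is $\langle g\rangle$-strict. Assume that $g$ is
trivial on $C$, or that $j(g)>0$ at $s$. Then for any $g$-invariant map
$Z_s\to B$,
$$\Delta_s^![\gamma(Z_s\cap Z^{(g)})]=\lambda(g,Z_s^\circ).$$
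\end{lem}

\begin{proof}
The assumption ensures that $\gamma$ maps the fiber into $P_s$. The cycle of
$Z_s$ is the sum of its components $D_i$. On $P_s$ the product of the
corresponding $u_i$ is $1$, so each is determined by the others. Hence the
part of $P_s$ over $D_i$ is the log product of $D_i$ over $k(s)$ with respect
to the other divisors. By Lemma \ref{loglef}, a preserved component
contributes $\lambda(g,D_i\cap Z_s^\circ)$. The remaining components
contribute zero to both sides.
\end{proof}

\begin{thm}\label{charp}
Let $G$ act by $F$-automorphisms on a finite extension $k$ of $F$, and let
$G_0$ be the kernel of this action. Let $Y$ be a quasi-projective $k$-scheme
with a compatible action of $G$ and an invariant $F$-morphism to $B$. Let
$\chi$ be a class function on $G$ whose restriction to $G_0$ is a virtual
character. Then $\lambda_G(\chi,Y)$ lies in the image of $\CH_0(B)\to A(B)$.
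\end{thm}

\begin{proof}
We use induction on $\dim Y$, for all $G$, $k$ and $\chi$ at once. By
Corollary \ref{reduce}(1) we may assume that $Y$ is integral.

Suppose $Y=\Spec k'$, and let $I\subseteq G_0$ be the kernel of the action on
$k'$. Then $\lambda(g,Y)$ is $[Y]$ for $g\in I$ and zero otherwise. So
$$\lambda_G(\chi,Y)=\Bigl(\frac1{|I|}\sum_{g\in I}\chi(g)\Bigr)\,
[\Spec k'^{\,G}],$$
and the coefficient is an integer.

Suppose $\dim Y>0$. Choose an invariant rational function that is
transcendental over $F$. By \ref{extend}(2) and the induction hypothesis, we
may replace $Y$ by an equivariantly birational projective $k$-variety over
$B$ on which this function is a morphism to $\mathbb P^1_F$. By Corollary
\ref{reduce}(2) we may then assume that $Y\to C$ is as in Theorem
\ref{alter}(2). Note that $C$ is a curve over $k$.

Let $\omega$ be the pullback to $C$ of a nonzero rational differential
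$\omega_0$ on $C/G$. Let $\Sigma\subset C$ be a finite stable set that
contains the images of the singular fibers, the zeros and poles of $\omega$,
and the ramification points of $C\to C/G$. Let $D$ be its preimage in $Y$. For
$s\in\Sigma$ define a class function on the stabilizer $G_s$ by
$$j_s(g)=\begin{cases}
j(g),\text{ computed at }s,&\text{if $g$ is nontrivial on $C$},\\
-\ord_s\omega-1&\text{if $g$ is trivial on $C$}.
\end{cases}$$
We claim that
\begin{equation}\label{gos}
\lambda(g,Y\setminus D)=
\sum_{s\in\Sigma,\ gs=s}j_s(g)\,\lambda(g,Y_s^\circ).
\end{equation}
By Lemma \ref{loglef}, the left side is obtained by intersecting
$\gamma(Y^{(g)})$ with the Cartier divisor $P_1$ and then applying
$\Delta_1^!$. The first intersection is the pullback of the intersection of
the log graph of $g$ with the log diagonal in the surface $P_C$. If $g$ is
nontrivial on $C$, the latter is the divisor $\sum j_s(g)[s]$. If $g$ is
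trivial on $C$, it is the first Chern class of the normal bundle
$\Omega_C(\Sigma)^\vee$, which is represented by the same expression. Now
Lemma \ref{fiber} gives \eqref{gos}.

Multiplying by $\chi(g)$ and averaging, we obtain
$$\lambda_G(\chi,Y)=\lambda_G(\chi,D)+
\sum_{s\in\Sigma/G}\lambda_{G_s}(\chi j_s,Y_s^\circ).$$
Let $G_{s,0}\subseteq G_0$ be the kernel of the action of $G_s$ on $k(s)$, and
let $I$ be its image in $\Aut C$. Let $n$ be the order of $\omega_0$ at the
image of $s$. Hurwitz's formula reads $\ord_s\omega+1=\sw_I(1)+|I|(n+1)$. So
on $G_{s,0}$ we have
$$j_s=-\sw_I-(n+1)\reg_I,$$
where $\reg_I$ is the regular character. By Theorem \ref{artin}, $\chi j_s$ is
a virtual character on $G_{s,0}$. The induction hypothesis therefore applies
to each $Y_s^\circ$ over $k(s)$, and it also applies to $D$ over $k$.
\end{proof}

\section{Integrality of the Swan class}\label{integral}

We return to the notation of Sections \ref{eta} and \ref{trace}. Theorem
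\ref{charp} produces closed points on the quotient of the closed fiber of a
model. To control all compactifications, we lift these points to places.

\begin{lem}\label{lift}
Let $G$ act over $X$ on a model $Z$ whose divisor $D$ is $G$-strict. Let
$y\in Z$ be a closed point with stabilizer $G_y$, and put
$n=[k(y):k(y)^{G_y}]$. Then $\frac1n\rho_Z[y]\in\Lambda(U)$.
\end{lem}

\begin{proof}
Let $q$ be a prime, let $Q$ be a Sylow $q$-subgroup of $G_y$, and let
$n_q=[k(y):k(y)^Q]$ be the $q$-part of $n$. By partial fractions it suffices
to show that $\frac1{n_q}\rho_Z[y]\in\Lambda(U)$ for each $q$.

We shall construct a valuation ring with an action of $Q$ and an equivariant
local homomorphism from $\OO_{Z,y}$ to it. The homomorphism will be an
isomorphism on residue fields and will send the generic point into $T$. By
restriction this gives a place $w$ of $T$ with $[w]_Z=[y]$. Let $v$ be the
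induced place of $U$. Since $Q$ acts over $U$, we have
$k(v)\subseteq k(y)^Q$. So $n_q$ divides $[k(y):k(v)]$, and Lemma \ref{rho}
finishes the proof.

Suppose $q=p$. A $p$-group acting on a nonzero $\mathbb F_p$-vector space
fixes a nonzero vector. Applying this repeatedly, we find a complete
$Q$-stable flag of $k(y)$-subspaces in the tangent space of $Z$ at $y$. On the
blow-up of $y$, the exceptional divisor and the corresponding linear
subspaces form a complete $Q$-stable flag of regular subschemes. It ends in a
point with residue field $k(y)$. We take the composite of the discrete
valuations of this flag.

Suppose $q\neq p$. Let $(\widehat\OO,\mathfrak m)$ be the completion of
$\OO_{Z,y}$, and let $t_0,\dots,t_m$ be equations of the components of $D$
through $y$. By strictness each ideal $(t_i)$ is $Q$-stable. The twisted group
ring $k(y)*Q$ is semisimple, so the span of the $t_i$ in
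$\mathfrak m/\mathfrak m^2$ has a stable complement $N$. By lifting
idempotents, lift $N$ to a finitely generated projective
$\widehat\OO*Q$-module $\widetilde N$. Then lift
$\widetilde N\to\mathfrak m/\mathfrak m^2$ to $\widetilde N\to\mathfrak m$.
The image is a stable ideal $\mathfrak a$ generated by lifts of a basis of
$N$. Thus $\widehat\OO/\mathfrak a$ is regular with regular parameters
$t_0,\dots,t_m$. We take the valuation of the stable flag
$(t_0)\subset(t_0,t_1)\subset\cdots$ in this ring. Its generic point maps into
$T$, because no $t_i$ is zero in $\widehat\OO/\mathfrak a$.
\end{proof}

\begin{thm}\label{equivariant}
Let $t$ be the trace of Theorem \ref{istrace}. Let a finite group $G$ act over
$U$ on a projective $U$-scheme $Y$, and let $\chi$ be a virtual character of
$G$. Then $t_G(\chi,Y)\in\Lambda(U)$.
\end{thm}

\begin{proof}
By induction on $\dim Y$ and Corollary \ref{reduce}, we may assume that $Y$ is
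the interior $T$ of a model $Z$, that $G$ acts on $Z$ over $X$, and that $D$
is $G$-strict. Put $B=Z_s/G$. Then $A(B)$ is the space of coinvariants of
$A(Z)$. As $\rho_Z$ is invariant, it factors through a map
$\bar\rho\colon A(B)\to A(\partial U)$. If $\bar y\in B$ is the image of a
closed point $y$, then $k(\bar y)=k(y)^{G_y}$, since these fields are perfect.
So Lemma \ref{lift} says that $\bar\rho$ maps the image of $\CH_0(B)$ into
$\Lambda(U)$.

Define a class function on $G$ by $j_L(g)=j(g)$ if $g$ is nontrivial on $L$,
and $j_L(g)=-\delta_{L/K}$ otherwise. Since $h_1(1)=\pi^{1-e}\Phi'(\pi)$, the
value of $\nu$ on $\Gamma_g$ is $j_L(g)/e$ in both cases. The divisor of
$\pi_K$ on $Z$ is $e[Z_s]$. So Theorem \ref{change} and Lemma \ref{fiber} give
$$t(g,T)=j_L(g)\,\bar\rho\bigl(\lambda(g,Z_s^\circ)\bigr),\qquad\text{hence}
\qquad t_G(\chi,T)=\bar\rho\bigl(\lambda_G(\chi j_L,Z_s^\circ)\bigr).$$
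Let $G_0$ be the kernel of the action on the residue field of $L$, and let $I$
be its image in $\Aut L$. By the transitivity of the logarithmic different, on
$G_0$ we have
$$j_L=-\sw_I-\delta_{L^I/K}\cdot\reg_I.$$
This is a virtual character by Theorem \ref{artin}. By Theorem \ref{charp},
$\lambda_G(\chi j_L,Z_s^\circ)$ comes from $\CH_0(B)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to treat $\Fl$-sheaves. A place of a subscheme of $U$ is a place
of $U$. So, by stratifying, we may assume that $U$ is smooth, affine and
connected, and that $\FF$ is trivialized by a connected finite \'etale Galois
cover $V$ with group $G$. Extend the Brauer character $\chi$ of $\FF$ to $G$
by evaluating it on $\ell$-regular parts. The result is a virtual character
(\cite{Se2}, 18.4). By \eqref{defsw} and Theorem \ref{istrace},
$$\Swb_U\FF=-t_G(\chi,V),\qquad\Sw_U\FF=t_G(\chi(1)-\chi,V).$$
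Both lie in $\Lambda(U)$ by Theorem \ref{equivariant}.
\end{proof}

\section{Some applications and questions}

The \emph{index} of a proper $F$-scheme is the greatest common divisor of the
degrees of its closed points. The first application sharpens the Hasse--Arf
theorem for Galois representations that come from cohomology.

\begin{cor}
Let $U$ and $\FF$ be as in Theorem \ref{main}, and let $X$ be any
compactification of $U$ over $\OO_K$. Then the index of $X_F$ divides
$$\sum_i(-1)^i\Sw_KH^i_c(U_{\overline K},\FF).$$
\end{cor}

\begin{proof}
By the conductor formula (\cite{KS3}, Theorem 2), the sum is the degree of
$\Swb_U\FF$. By Theorem \ref{main}, this is the degree of a zero-cycle on
$X_F$ with integer coefficients.
\end{proof}

The next corollary is an analogue of Theorem \ref{artin} with values in
zero-cycles.

\begin{cor}
Let $V\to U$ be a finite \'etale Galois cover of smooth connected
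quasi-projective $K$-varieties, with group $G$. There are places $v_i$ of $U$
and virtual characters $\psi_i$ of $G$ such that
$$J(\sigma)=\sum_{i=1}^r\psi_i(\sigma)[v_i]\qquad\text{for all }\sigma\in G.$$
In particular $J(\sigma^a)=J(\sigma)$ for every integer $a$ prime to $|G|$.
\end{cor}

\begin{proof}
Expand the class function $J=t(-,V)$ in irreducible characters. By Theorem
\ref{equivariant} the coefficients lie in $\Lambda(U)$, which gives the
formula. Now apply an automorphism of $\Qb$ that raises the $|G|$-th roots of
unity to the power $a$. It fixes $J(\sigma)$ and the $[v_i]$, and it sends
$\psi_i(\sigma)$ to $\psi_i(\sigma^a)$.
\end{proof}

Our reductions use rational equivalence on the whole closed fiber, so they
lose track of supports. They also involve choices, which affect the integral
class only through the kernel of
$F_0\GG(\partial_FU)_\ZZ\to A(\partial U)$. We end with the two questions
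that this leaves.

\begin{ques}\label{support}
Let $V\to U$ trivialize $\FF$. Is the refined Swan class of \cite{KS3}, taken
modulo rational equivalence on the wild ramification locus only, an integer
combination of places at which $V\to U$ is wildly ramified?
\end{ques}

\begin{ques}
Can the lifts of $\Swb_U\FF$ to $F_0\GG(\partial_FU)_\ZZ$ be chosen additively
in $\FF$ and compatibly with direct images with compact support?
\end{ques}

\begin{thebibliography}{KS3}

\bibitem[Ab1]{Ab1} T. Abe, \emph{Ramification theory from homotopical point of
view, I}, arXiv:2206.02401.

\bibitem[Ab2]{Ab2} T. Abe, \emph{On the Serre conjecture for Artin characters
in the geometric case}, arXiv:2405.19601.

\bibitem[Bo]{Bo} M. V. Bondarko, \emph{Weights for relative motives: relation
with mixed complexes of sheaves}, Int. Math. Res. Not. (2014), 4715--4767.

\bibitem[CD]{CD} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories
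of mixed motives}, Springer, 2019.

\bibitem[CH]{CH} A. Corti and M. Hanamura, \emph{Motivic decomposition and
intersection Chow groups, I}, Duke Math. J. 103 (2000), 459--522.

\bibitem[Da]{Da} H. Dao, \emph{Asymptotic behavior of Tor over complete
intersections and applications}, arXiv:0710.5818.

\bibitem[dJ]{dJ} A. J. de Jong, \emph{Families of curves and alterations},
Ann. Inst. Fourier 47 (1997), 599--621.

\bibitem[Ei]{Ei} D. Eisenbud, \emph{Homological algebra on a complete
intersection, with an application to group representations}, Trans. Amer.
Math. Soc. 260 (1980), 35--64.

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, second edition,
Springer, 1998.

\bibitem[GS]{GS} H. Gillet and C. Soul\'e, \emph{Motivic weight complexes for
arithmetic varieties}, J. Algebra 322 (2009), 3088--3141.

\bibitem[He]{He} D. H\'ebert, \emph{Structure de poids \`a la Bondarko sur les
motifs de Beilinson}, Compos. Math. 147 (2011), 1447--1462.

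\bibitem[Ho]{Ho} M. Hochster, \emph{The dimension of an intersection in an
ambient hypersurface}, Lecture Notes in Math. 862, Springer, 1981, 93--106.

\bibitem[Ji]{Ji} F. Jin, \emph{Borel--Moore motivic homology and weight
structure on mixed motives}, Math. Z. 283 (2016), 1149--1183.

\bibitem[KS1]{KS1} K. Kato and T. Saito, \emph{On the conductor formula of
Bloch}, Publ. Math. IH\'ES 100 (2004), 5--151.

\bibitem[KS2]{KS2} K. Kato and T. Saito, \emph{Ramification theory for
varieties over a perfect field}, Ann. of Math. 168 (2008), 33--96.

\bibitem[KS3]{KS3} K. Kato and T. Saito, \emph{Ramification theory for
varieties over a local field}, Publ. Math. IH\'ES 117 (2013), 1--178;
arXiv:1007.0310.

\bibitem[Ol]{Ol} M. Olsson, \emph{Motivic cohomology, localized Chern classes,
and local terms}, Manuscripta Math. 149 (2016), 1--43.

\bibitem[Sa]{Sa} T. Saito, \emph{The characteristic cycle and the singular
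support of a constructible sheaf}, Invent. Math. 207 (2017), 597--695.

\bibitem[Se1]{Se1} J.-P. Serre, \emph{Local fields}, Springer, 1979.

\bibitem[Se2]{Se2} J.-P. Serre, \emph{Linear representations of finite groups},
Springer, 1977.

\bibitem[Vi]{Vi} I. Vidal, \emph{Th\'eorie de Brauer et conducteur de Swan},
J. Algebraic Geom. 13 (2004), 349--391.

\bibitem[Zh]{Zh} W. Zheng, \emph{Sur l'ind\'ependance de $l$ en cohomologie
$l$-adique sur les corps locaux}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009),
291--334.

\end{thebibliography}

\end{document}
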